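\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\varepsilon}
\def\X{\overline{X}}
\begin{document}
\title{\large\bf A SHORT PROOF OF GRIGORIEV'S BOUND ON THE NUMBER OF ZEROS OF ABELIAN INTEGRALS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We reprove Grigoriev's theorem on the zeros of complete Abelian integrals lying at a given distance from the critical values. The proof uses classical function theory, and replaces the doubly exponential bound by a polynomial one.
\end{abstract}

\bigskip
{\bf 0. Introduction.}

The infinitesimal form of Hilbert's sixteenth problem asks how many zeros a complete Abelian integral can have when the Hamiltonian and the integrand have degree at most $d$. Khovanskii [Kh] and Varchenko [Var] showed that this number is bounded in terms of $d$. Grigoriev [Gr] found an estimate, uniform in the Hamiltonian and doubly exponential in $d$, for the zeros which stay away from infinity and from the critical values. He constructs Picard-Fuchs equations over $\Z$ depending on parameters, proves that they are never singularly perturbed, and bounds their coefficients by effective elimination of quantifiers. Yakovenko [Y] simplified this scheme in the setting of linear systems with polynomial or rational coefficients. Binyamini, Novikov and Yakovenko [BNY] developed it into a doubly exponential bound which also covers the zeros near the critical values.

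Here Grigoriev's theorem is proved without Picard-Fuchs equations, heights or real algebraic geometry. The model for the argument is the following fact: by the maximum principle, the maxima of a polynomial of degree $N$ on two concentric discs differ at most by the $N$-th power of the ratio of the radii, whatever its coefficients are. The resulting bound is polynomial in $d$, which to our knowledge is new.

Let us fix the terminology. A polynomial $H\in\C[x,y]$ is {\em regular at infinity} if its highest homogeneous part has no multiple factors. Its level curves $X_t=\{H=t\}$ then form a locally trivial bundle over $\C-\Sigma_H$, where $\Sigma_H$ is the set of critical values. By B\'ezout's theorem, $|\Sigma_H|\le(\deg H-1)^2$. A homology class of a fiber can be transported along paths in $\C-\Sigma_H$. This gives a {\em continuously varying cycle} $\g(t)$, and, for polynomials $P,Q$, a multivalued analytic function
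$$
I_\g(t)=\int_{\g(t)}P\,dx+Q\,dy.\leqno 0.1)
$$

{\bf Definition 0.1 [Gr].} A domain is {\em simple in} $\C-\Sigma_H$ if it avoids some system of pairwise disjoint closed rays, one starting at each point of $\Sigma_H$.

{\bf Theorem 0.2.} {\it There are universal constants $C,c>0$ with the following property. Let $H,P,Q\in\C[x,y]$ have degree at most $d$, with $H$ regular at infinity, and let $0<\rho\le1$. Suppose that $U$ is simple in $\C-\Sigma_H$, lies in the unit disc, and satisfies ${\rm dist}(U,\Sigma_H)\ge\rho$. Then a branch of 0.1) on $U$ which is not identically zero has at most
$$
C\,d^{10}\rho^{-2}\ \le\ \left({2\over\rho}\right)^{2^{d^c}}
$$
zeros, counted with multiplicities.}

If $\deg H\le 1$, all the integrals vanish. We therefore assume, here and below, that $d\ge\deg H\ge2$.

{\bf Remark 0.3.} The larger of the two bounds is Theorem 0.2 of [Gr]. The restriction on $\rho$ is tacit in that statement and explicit in Corollary 4.5 of [Gr]. It is needed, since for $\rho>2$ that bound is less than $1$. Unlike [BNY], we do not count zeros arbitrarily close to $\Sigma_H$.

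Section 1 bounds the number of zeros of any linear combination of the components of a holomorphic vector function $F$, given the growth of the products $F\wedge F'\wedge\dots\wedge F^{(k-1)}$ from one disc to a larger one. Its two lemmas are known. The first comes from Voorhoeve [Vo] and Khovanskii and Yakovenko [KY], and the second is the complex form of an inequality of Voorhoeve and van der Poorten [VP]; see also the survey [NY2]. Wronskians and growth estimates were applied to Abelian integrals, for a fixed Hamiltonian, by Il'yashenko, Novikov and Yakovenko [IY], [NY1]. These papers are the closest to ours in method.

Section 2 collects classical facts about periods. The main one is that the Hodge norm varies at a bounded rate in the hyperbolic metric of the base (see [SS] for the general theory). It was used by Deligne [De] to bound monodromy, and it is related to the zeros of sections of flat bundles in the study of Lyapunov exponents [EKMZ]. We include proofs of these known lemmas.

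Section 3 derives the required growth estimate from the maximum principle. This estimate, together with the choice of basis in Proposition 1.3 which passes it to scalar Wronskians, is the new part of the argument. Section 4 finishes the proof.

Throughout, $D_r=\{|t|\le r\}$, and $\D$ is the open unit disc. The symbol $O(x)$ means a quantity whose modulus is at most a {\em universal} constant times $x$. By contrast, ``const'' may depend on all the data except $t$; such constants never enter the final bound.

\bigskip
{\bf 1. Exterior products control the zeros of linear combinations.}

Let $S$ be a circle $|t|=r$, $1<r<2$. For a function $f$ holomorphic and nonvanishing near $S$, put
$$
V(f)={1\over2\pi}\int_S|d\arg f|.
$$
Clearly $V(fg^{\pm1})\le V(f)+V(g)$. If $f$ is holomorphic on $D_2$, it has at most $V(f)$ zeros in $D_1$, by the argument principle. The estimates below do not depend on $r$ and involve only finitely many functions, none identically zero. We always choose $S$ to avoid their zeros.

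{\bf Lemma 1.1 [Vo], [KY].} {\it i) If $f$ is not constant, then $V(f)\le V(f')+1$.

ii) Let $f\not\equiv0$ be holomorphic on $D_4$, and let $\max_{D_4}|f|\le e^b|f(t_0)|$ for some $t_0\in D_1$. Then $V(f)=O(b)$.}

{\bf Proof.} i) Write $t=re^{i\theta}$, and let a dot denote $d/d\theta$. Put $\alpha=\arg f$, $\psi=\arg(\dot f/f)$ and $\e={\rm sign}\,\sin\psi$. Since $\dot\alpha={\rm Im}(\dot f/f)$, we have $|\dot\alpha|=\e\dot\alpha$. Almost everywhere, $\e\dot\psi$ is the derivative of the periodic Lipschitz function ${\rm dist}(\psi,2\pi\Z)$, so its integral over $S$ is zero. As $\alpha+\psi=\arg\dot f$ and $\dot f=itf'$,
$$
2\pi V(f)=\int_0^{2\pi}\e\,(\dot\alpha+\dot\psi)\,d\theta\le\int_S|d\arg\dot f|\le2\pi V(f')+2\pi.
$$

ii) Assume $\max_{D_4}|f|=1$. Write $f=\beta_1\cdots\beta_\nu\, g$, where the $\beta_j$ are the Blaschke factors of the disc $D_4$ which correspond to the zeros of $f$ in $D_3$. Then $|g|\le1$ on $D_4$ and $|\beta_j(t_0)|\le16/19$, so $\nu=O(b)$. Each $\beta_j$ maps $S$ bijectively onto a circle, so $V(\beta_j)\le1$. The function $-\log|g|$ is harmonic and nonnegative on $D_3$, and is at most $b$ at $t_0$. By Harnack's inequality its gradient, whose length is $|g'/g|$, is $O(b)$ on $D_2$. Hence $V(g)=O(b)$. \ $\Box$

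Below, $W(f_1,\dots,f_k)$ denotes the Wronskian.

{\bf Lemma 1.2 (cf. [VP]).} {\it Let $f_1,\dots,f_n$ be linearly independent holomorphic functions on $D_4$, and let $W_k=W(f_1,\dots,f_k)$. Every nonzero linear combination $h$ of $f_1,\dots,f_n$ satisfies}
$$
V(h)\le n+4\sum_{k=1}^nV(W_k).
$$

{\bf Proof.} Let $h=c_1f_1+\dots+c_lf_l$ with $c_l\ne0$. Put $W_0=1$, and $h_k=W(f_1,\dots,f_k,h)$ for $0\le k<l$. None of the $h_k$ is identically zero, $h_0=h$, and $h_{l-1}=c_lW_l$. For $1\le k<l$ there is the classical identity
$$
\left({h_{k-1}\over W_k}\right)'={W_{k-1}h_k\over W_k^2}.
$$
Indeed, both sides are linear differential operators of order $k$ applied to $h$; these operators annihilate $f_1,\dots,f_k$ and have the same leading coefficient. By i) of Lemma 1.1,
$$
V(h_{k-1})\le V(W_k)+V(h_{k-1}/W_k)\le V(h_k)+V(W_{k-1})+3V(W_k)+1.
$$
Add these inequalities and use $V(h_{l-1})=V(W_l)$. \ $\Box$

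{\bf Proposition 1.3.} {\it Let $F$ be a holomorphic function on $D_4$ with values in a Hermitian space $E$ of dimension $n$. Put $G_k=F\wedge F'\wedge\dots\wedge F^{(k-1)}$, and suppose that for some $B\ge1$
$$
\max_{D_4}\|G_k\|\le e^B\max_{D_{1/2}}\|G_k\|,\qquad k=1,\dots,n.\leqno 1.1)
$$
Let $f\not\equiv0$ be holomorphic on $D_4$, and let $f^{(m)}$ be a linear combination of the components of $F$. Then $f$ has at most $m+O(nB)$ zeros in $D_1$.}

{\bf Proof.} The case $f^{(m)}\equiv0$ is trivial, and we exclude it. Replacing $E$ by the span of the values of $F$, we may assume that the components of $F$ are linearly independent. Then no $G_k$ is identically zero.

The function $v_k=\log\max_{D_4}\|G_k\|-\log\|G_k\|$ is superharmonic and nonnegative on $D_4$. By 1.1), it is at most $B$ at some point of $D_{1/2}$. The Poisson kernel of the unit disc at that point is at least $1/3$, so the mean of $v_k$ over the unit circle is at most $3B$. Hence this circle contains a point $t_0$ with
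$$
v_1(t_0)+\dots+v_n(t_0)\le3nB.
$$

In particular $G_n(t_0)\ne0$. Apply the Gram-Schmidt process to $F(t_0),\dots,F^{(n-1)}(t_0)$, and let $f_1,\dots,f_n$ be the components of $F$ in the resulting orthonormal basis $e_1,\dots,e_n$. The Wronskian $W_k=W(f_1,\dots,f_k)$ is the component of $G_k$ along $e_1\wedge\dots\wedge e_k$, and at $t_0$ all other components of $G_k$ vanish. Therefore
$$
\max_{D_4}|W_k|\le\max_{D_4}\|G_k\|=e^{v_k(t_0)}|W_k(t_0)|.
$$
By ii) of Lemma 1.1, $\sum_kV(W_k)=O(nB)$. Lemma 1.2 gives $V(f^{(m)})=O(nB)$, and i) of Lemma 1.1, applied $m$ times, gives $V(f)\le m+O(nB)$. \ $\Box$

\bigskip
{\bf 2. The vector of periods and its Hodge norm.}

In this section and the next, $H,P,Q$ are as in Theorem 0.2, {\em all critical points of $H$ are nondegenerate, and $\Sigma_H$ does not meet $D_5$.} Put $d_0=\deg H$. The projective closures $\X_t$ cross the line at infinity transversally, at $d_0$ points which do not depend on $t$. For $t\notin\Sigma_H$ they are smooth curves of genus $g=(d_0-1)(d_0-2)/2$.

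{\bf Lemma 2.1.} {\it For every branch of 0.1) and every $j\ge0$:

i) $|I_\g^{(j)}(t)|\le{\rm const}\,|t-a|^{-j}$ as $t\to a\in\C$ with $\arg(t-a)$ bounded;

ii) $|I_\g^{(j)}(t)|\le{\rm const}\,|t|^{d+1-j}$ as $t\to\infty$ with $\arg t$ bounded.}

{\bf Proof.} By Cauchy's inequalities, it suffices to treat $j=0$.

i) Surround each critical point lying on $X_a$ by a small bidisc $|u|,|v|\le\e$, in coordinates in which $H=a+uv$. By Ehresmann's theorem, the parts of the curves $X_t$ outside the bidiscs form a trivial family over a full neighbourhood of $a$. The parts inside are the annuli $uv=t-a$. So $\g(t)$ is represented by finitely many arcs carried by the trivialization, and finitely many arcs which cross the annuli. Along an arc of the second kind, $\arg u$ changes by $\pm\arg(t-a)$ plus a bounded amount. Such an arc can be composed of a path of bounded length on the circle $|u|=\e$ and a piece of a hyperbola on which $\arg u$ is constant. Thus $\g(t)$ has representatives of bounded length in a bounded subset of $\C^2$.

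ii) Put $t=\xi^{-d_0}$ and $H_\xi(x,y)=\xi^{d_0}H(x/\xi,y/\xi)$. This is a polynomial in $\xi,x,y$, and $H_0$ is the highest homogeneous part of $H$. For small $\xi$, including $\xi=0$, the curves $\{H_\xi=1\}$ are smooth and transversal to the line at infinity, so they form a trivial family. Dilation by $1/\xi$ takes $\{H_\xi=1\}$ to $X_t$. Hence $\g(t)$ is the dilation of a cycle of bounded length lying in a bounded set, and $|I_\g(t)|\le{\rm const}\,|\xi|^{-d-1}\le{\rm const}\,|t|^{d+1}$. \ $\Box$

The kernel of the surjection $H_1(X_t,\Z)\to H_1(\X_t,\Z)$ is generated by small loops around the points at infinity. The integral 0.1) over such a loop is single valued, so by Lemma 2.1 it is a polynomial of degree at most $d+1$. Put $m=d+2$. Then $I^{(m)}_\g(t)$ depends only on the class of $\g(t)$ on the compact curve, and the formula
$$
F(t):\ \g\mapsto I_\g^{(m)}(t)\leqno 2.1)
$$
defines an element of $H^1(\X_t,\C)$.

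Let $\Sigma=\Sigma_H\cup\{6,7\}$. The two extra points ensure that there is a universal covering $\pi:\D\to\C-\Sigma$, which we normalize by $\pi(0)=0$. Transport of cycles over $\D$ identifies all the spaces $H^1(\X_{\pi(z)},\C)$ with $E=H^1(\X_0,\C)$, and likewise for homology. In this way $F$ becomes a holomorphic function $\D\to E$. {\em Its derivatives are always taken with respect to $t=\pi(z)$.}

Let $\s$ be the distance in the hyperbolic metric $|dz|/(1-|z|^2)$ on $\D$. This metric descends to a metric $\lambda(t)|dt|$ on $\C-\Sigma$. We have
$$
\cosh^2\s(z,w)={|1-\bar wz|^2\over(1-|z|^2)(1-|w|^2)},\leqno 2.2)
$$
$$
\lambda(t)={1\over|\pi'(z)|(1-|z|^2)}\le{1\over{\rm dist}(t,\Sigma)},\qquad t=\pi(z).\leqno 2.3)
$$
The inequality is the Schwarz lemma for a branch of $\pi^{-1}$ on the disc of radius ${\rm dist}(t,\Sigma)$ about $t$.

We recall the Hodge norm. For a holomorphic 1-form $\eta$ on $\X_{\pi(z)}$, let $\|\eta\|^2={i\over2}\int\eta\wedge\bar\eta$. For a real homology class $\g$, let
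$$
\|\g\|_z=\max_{\|\eta\|\le1}\Big|\int_\g\eta\,\Big|.
$$
This is a Euclidean norm, since its square is $\sum_j|\int_\g\eta_j|^2$ for an orthonormal basis $\eta_1,\dots,\eta_g$. The dual norm on real cohomology extends to a Hermitian norm on $E$, and induces one on each $\Lambda^kE$. All these norms are denoted by $\|\cdot\|_z$.

{\bf Lemma 2.2.} {\it For $v\in\Lambda^kE$ and $z,w\in\D$, we have $\|v\|_w\le e^{k\s(z,w)}\|v\|_z$.}

{\bf Proof.} Complete a real homology class $\g\ne0$ to a real symplectic basis $a_1=\g,a_2,\dots,a_g$, $b_1,\dots,b_g$. By Riemann's bilinear relations, for each $q\in\C^g$ there is a unique holomorphic form on $\X_{\pi(z)}$ with $a$-periods $q$. Its $b$-periods are $\tau(z)q$, with $\tau(z)$ a symmetric matrix, and the square of its norm is
$$
h_q(z)=\bar q^{\,T}\,{\rm Im}\,\tau(z)\,q.
$$
The matrix $\tau(z)$ is holomorphic in $z$, because so are the periods of the basis $x^iy^j\,dx/H_y$, $i+j\le d_0-3$, of holomorphic forms. Thus for $q\ne0$ the function $h_q$ is positive and harmonic on $\D$, and Harnack's inequality gives $h_q(z)\le e^{2\s(z,w)}h_q(w)$. By the definition of the norm,
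$$
\|\g\|_z^{-2}=\min_{q_1=1}h_q(z).
$$
So the norms $\|\cdot\|_z$ and $\|\cdot\|_w$ on real homology differ by a factor of at most $e^{\s(z,w)}$, in either direction. Passing to a basis orthogonal for both, we see that the same is true on $E$, and that on $\Lambda^kE$ the factor is at most $e^{k\s(z,w)}$. \ $\Box$

\bigskip
{\bf 3. A uniform bound on the growth of the exterior products.}

Let $z(t)$ be the branch of $\pi^{-1}$ on $D_5$ with $z(0)=0$.

{\bf Proposition 3.1.} {\it The function $F(z(t))$, with values in the Hermitian space $(E,\|\cdot\|_0)$, satisfies 1.1) with $B=O(d^6)$.}

{\bf Proof.} Fix $k\le2g$, and let $G=F\wedge F'\wedge\dots\wedge F^{(k-1)}:\D\to\Lambda^kE$. We may assume $G\not\equiv0$. Define
$$
\Phi(z)=\sup_{w\in\D}\ {\|G(z)\|_w\over\cosh^k\s(z,w)}.
$$
Taking $w=z$ for the lower bound, and using Lemma 2.2 and $e^\s\le2\cosh\s$ for the upper one, we get
$$
\|G(z)\|_z\le\Phi(z)\le2^k\|G(z)\|_z.\leqno 3.1)
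$$
A deck transformation $T$ preserves $\s$, and its monodromy operator $M$ satisfies $G(Tz)=MG(z)$ and $\|Mv\|_{Tw}=\|v\|_w$. So $\Phi$ is a single valued function of $t\in\C-\Sigma$.

We claim that $\log(\lambda^{k/2}\Phi)$ is subharmonic. By 2.2) and 2.3),
$$
\lambda^{k/2}\Phi=|\pi'(z)|^{-k/2}\ \sup_{w\in\D}\left\|{(1-|w|^2)^{k/2}\over(1-\bar wz)^k}\,G(z)\right\|_w .
$$
For each fixed $w$, the expression under the supremum is a fixed norm of a holomorphic function of $z$, so its logarithm is subharmonic. By 3.1) these expressions are locally bounded in $z$, uniformly in $w$. They are therefore equicontinuous, by Cauchy's inequalities, and their supremum is continuous. Since $\log|\pi'|$ is harmonic, the claim follows.

We next find the exponents with which $\lambda^{k/2}\Phi$ can grow. Let $t\to a\in\Sigma$. Reach $t$ from a fixed point near $a$ by at most one turn along a circle about $a$, followed by a radial segment. By 2.3), this path has hyperbolic length at most $\log(1/|t-a|)+{\rm const}$. By Lemma 2.2, at the end $z$ of its lift, the vectors of a fixed basis of $E$ have norm at most ${\rm const}/|t-a|$. By Lemma 2.1, the coordinates of $F^{(j)}$ in this basis have modulus at most ${\rm const}\,|t-a|^{-m-j}$. Thus $\|F^{(j)}\|_z\le{\rm const}\,|t-a|^{-m-k}$ for $j<k$, and 2.3) and 3.1) give
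$$
\lambda^{k/2}\Phi\le{\rm const}\,|t-a|^{-p},\qquad p=k(m+k+1).
$$
As $t\to\infty$, the analogous path has length at most $\log|t|+{\rm const}$. The basis vectors then have norm at most ${\rm const}\,|t|$, while the coordinates of $F^{(j)}$ have modulus at most ${\rm const}/|t|$, since $m=d+2$. So $\lambda^{k/2}\Phi$ is bounded near infinity.

Now put $N=p\,|\Sigma|$ and
$$
u(t)=\log(\lambda^{k/2}\Phi)+p\sum_{a\in\Sigma}\log|1-t/a|.
$$
The function $u(t)-N\log|t|$ is subharmonic outside $\Sigma\cup\{0\}$, and is bounded above near $\Sigma$ and near infinity. These singularities are therefore removable. The maximum principle in the exterior of $D_{1/2}$ gives
$$
\max_{D_4}u\le\max_{D_{1/2}}u+N\log8.\leqno 3.2)
$$
None of the nonuniform constants appears in this inequality.

It remains to compare $u$ with $\log\|G\|_0$ for $t\in D_4$. There $|z(t)|\le4/5$, by the Schwarz lemma. Since $z(t)$ is univalent on $D_5$, Koebe's distortion theorem gives $\log|z'(t)/z'(0)|=O(1)$, and hence $\log\lambda(t)=\log\lambda(0)+O(1)$. By 3.1) and Lemma 2.2, $\log\Phi=\log\|G\|_0+O(k)$. Finally, $\log|1-t/a|=O(1)$ for $a\in\Sigma$, because $|a|>5$. Altogether
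$$
u(t)=\log\|G(z(t))\|_0+{k\over2}\log\lambda(0)+O(N),\qquad t\in D_4.
$$
When this is substituted in 3.2), the term with $\lambda(0)$ cancels, and we obtain 1.1) with $B=O(N)$. Since $k$, $m$ and $|\Sigma|$ are all $O(d^2)$, we have $N=O(d^6)$. \ $\Box$

\bigskip
{\bf 4. The bound on the number of zeros.}

{\bf Corollary 4.1.} {\it Let $H,P,Q$ be as in Theorem 0.2. Let $\Delta$ be an open disc such that the concentric closed disc of five times the radius does not meet $\Sigma_H$. Then a branch of 0.1) on $\Delta$ which is not identically zero has $O(d^8)$ zeros in $\Delta$.}

{\bf Proof.} Replacing $H$ by $\alpha H+\beta$, we may assume that $\Delta$ is the unit disc. Suppose first that the critical points of $H$ are nondegenerate. By 2.1), $I_\g^{(m)}$ is a linear combination of the components of $F$. Propositions 3.1 and 1.3 bound the number of zeros of $I_\g$ by $m+O(2g\cdot d^6)=O(d^8)$.

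In general, Sard's theorem for the map ${\rm grad}\,H$ provides linear functions $L\to0$ such that $H+L$ has only nondegenerate critical points. The polynomials $H+L$ are regular at infinity. Since $|{\rm grad}\,H|\to\infty$ at infinity, their critical points approach those of $H$, so for small $L$ their critical values lie outside $D_5$. The corresponding integrals converge to $I_\g$ uniformly on $D_1$. By Hurwitz's theorem, the bound passes to the limit. \ $\Box$

{\bf Proof of Theorem 0.2.} The given branch extends from $U$ to the simply connected domain $\Omega$ obtained by removing from $\C$ the rays of Definition 0.1. Cover $U$ by $O(\rho^{-2})$ open discs of radius $\rho/7$, each of which meets $U$. Corollary 4.1 applies to every such disc $\Delta$.

The rays start outside $\Delta$, so they cut it along at most $|\Sigma_H|$ disjoint chords. Hence $\Delta\cap\Omega$ has at most $|\Sigma_H|+1\le d^2$ components. On each component, our function agrees with a nonzero branch of 0.1) defined on all of $\Delta$. The number of zeros in $U$ is therefore at most
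$$
O(\rho^{-2})\cdot d^2\cdot O(d^8)\le C\,d^{10}\rho^{-2},
$$
with a universal $C\ge1$. Since $2/\rho\ge2$, this does not exceed $(2/\rho)^{2+\log_2(Cd^{10})}$. For a large enough universal $c$, the exponent is at most $2^{d^c}$ for all $d\ge2$. \ $\Box$

\bigskip
\begin{center}{\bf REFERENCES}\end{center}
\setlength{\parindent}{0pt}

{\bf [BNY]}. Binyamini, G.; Novikov, D.; Yakovenko, S. On the number of zeros of Abelian integrals: a constructive solution of the infinitesimal Hilbert sixteenth problem. {\it Invent. Math.} 181 (2010), 227--289.

{\bf [De]}. Deligne, P. Un th\'eor\`eme de finitude pour la monodromie. In {\it Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

{\bf [EKMZ]}. Eskin, A.; Kontsevich, M.; M\"oller, M.; Zorich, A. Lower bounds for Lyapunov exponents of flat bundles on curves. {\it Geom. Topol.} 22 (2018), 2299--2338.

{\bf [Gr]}. Grigoriev, A. Uniform asymptotic bound on the number of zeros of Abelian integrals. arXiv:math/0305248 (2003).

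{\bf [IY]}. Il'yashenko, Yu.; Yakovenko, S. Double exponential estimate for the number of zeros of complete Abelian integrals and rational envelopes of linear ordinary differential equations with an irreducible monodromy group. {\it Invent. Math.} 121 (1995), 613--650.

{\bf [Kh]}. Khovanskii, A. Real analytic manifolds with the property of finiteness, and complex abelian integrals. {\it Funktsional. Anal. i Prilozhen.} 18 (1984), no. 2, 40--50.

{\bf [KY]}. Khovanskii, A.; Yakovenko, S. Generalized Rolle theorem in $\R^n$ and $\C$. {\it J. Dynam. Control Systems} 2 (1996), 103--123.

{\bf [NY1]}. Novikov, D.; Yakovenko, S. Simple exponential estimate for the number of real zeros of complete Abelian integrals. {\it Ann. Inst. Fourier} 45 (1995), 897--927.

{\bf [NY2]}. Novikov, D.; Yakovenko, S. Rolle models in the real and complex world. arXiv:2302.03513 (2023).

{\bf [SS]}. Sabbah, C.; Schnell, C. Degenerating complex variations of Hodge structure in dimension one. arXiv:2206.08166 (2022).

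{\bf [Var]}. Varchenko, A. Estimation of the number of zeros of an abelian integral depending on a parameter, and limit cycles. {\it Funktsional. Anal. i Prilozhen.} 18 (1984), no. 2, 14--25.

{\bf [Vo]}. Voorhoeve, M. On the oscillation of exponential polynomials. {\it Math. Z.} 151 (1976), 277--294.

{\bf [VP]}. Voorhoeve, M.; van der Poorten, A. J. Wronskian determinants and the zeros of certain functions. {\it Indag. Math.} 37 (1975), 417--424.

{\bf [Y]}. Yakovenko, S. Oscillation of linear ordinary differential equations: on a theorem by A. Grigoriev. arXiv:math/0409198 (2004).

\end{document}
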